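# The Calogero–Moser derivative NLS in $L^2(\mathbb R)$: exact blow-up criterion, soliton resolution and generic global regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the focusing Calogero–Moser derivative NLS for arbitrary data in the critical space $L^2(\mathbb R)$, with no smallness, chirality, regularity or decay assumption. The solution blows up at the first time $T$ for which the Lax operator of $e^{ix^2/4T}u_0$ has an eigenvalue. We prove soliton resolution for every solution and identify the blow-up points, velocities and radiation in terms of the data. An open dense set of data gives global scattering solutions, so there is no stable blow-up at any mass. We also continue every solution canonically past blow-up, and construct chiral Schwartz data that blow up at any prescribed finite set of points.

## 1. Introduction

We consider
$$i\partial_tu+\partial_x^2u+2D\Pi(|u|^2)\,u=0,\qquad x\in\mathbb R,\tag{CM}$$
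where $D=-i\partial_x$ and $\Pi=\mathbf 1_{D>0}$. The equation is $L^2$-critical. Functions in $L^2_+=\Pi L^2$ are called *chiral*, and $H^k_+$, $\mathcal S_+$ denote the chiral Sobolev and Schwartz spaces. The Lax operator is $L_u=D-u\Pi\bar u$. The solitons, all of mass $2\pi$, form the set
$$\mathcal M=\Big\{\mathcal R_{\gamma,\mu,y}(x)=\frac{e^{i\gamma}\sqrt{2\mu}}{x-y+i\mu}:\ \gamma,y\in\mathbb R,\ \mu>0\Big\}.$$

### Previous results

*Cauchy problem.* Gérard and Lenzmann [GL] found the Lax pair, constructed multisolitons, and proved global existence in $H^1_+$ for mass at most $2\pi$. Killip, Laurens and Vişan [KLV] proved an explicit formula for chiral solutions and global well-posedness in $L^2_+$ below mass $2\pi$. Without chirality, local well-posedness holds in $H^\sigma$ for $\sigma>1/2$ [MP], and in fact for $\sigma>0$ [CFL]. In $L^2(\mathbb R)$, well-posedness and scattering are known for small data [H]. Further chiral scattering results appear in [KLMV] and, for the defocusing equation, in [C].

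*Blow-up.* Kim, Kim and Kwon [KKK] constructed one-bubble blow-up at scale $(T-t)^2$ from chiral Schwartz data. They predicted on formal grounds that it is unstable. The rates $(T-t)^{2k}$ were constructed in [JK], and single-bubble blow-up was classified in [JKKK]. Blow-up on the torus was obtained in [CL].

*Soliton resolution.* Kim and Kwon [KK] proved it for $H^1$ blow-up solutions and for global solutions in the weighted space $H^{1,1}$. Tian and Zhang [TZ] study large chiral data in $L^2_+$ and obtain resolution under additional spectral and rigidity hypotheses.

To our knowledge, the following problems were open:

- the large-data problem in $L^2(\mathbb R)$;
- unconditional soliton resolution in the critical space;
- a characterization of the blow-up data in $L^2(\mathbb R)$;
- whether any blow-up is stable;
- the existence of multi-bubble blow-up from smooth data.

### New results

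We write $\|\cdot\|$ for the $L^2$ norm and $\langle f,g\rangle=\int f\bar g$, and use the unitary Fourier transform. Put $M_t=e^{ix^2/4t}$. For $t>0$ put
$$\mathcal T_tw(x)=(2it)^{-1/2}e^{ix^2/4t}\,w(x/2t),\qquad\text{so that}\qquad e^{it\partial_x^2}f=\mathcal T_t\widehat{M_tf}.$$

In Section 2 we realize $L_v$ as a self-adjoint operator on all of $L^2(\mathbb R)$, for every $v\in L^2$. It has a finite number $N(v)$ of eigenvalues, all simple. Formula (2.4) defines a nonlinear Fourier transform $\mathcal N:L^2\to L^2$ with
$$\|\mathcal N(v)\|^2=\|v\|^2-2\pi N(v).\tag{1.1}$$
Define
$$\Sigma(u)=\{(s,\lambda)\in\mathbb R^2:\ \lambda\text{ is an eigenvalue of }L_{e^{isx^2/2}u}\}.$$

A *classical solution* is a solution in $C_tH^3$. As in [KLV], a *solution* is a function in $C_tL^2$ that is, on each compact time interval, a uniform $L^2$ limit of classical solutions. The symmetry $u(t,x)\mapsto\bar u(-t,-x)$ reduces negative times to positive times.

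**Theorem 1 (Cauchy problem and lifespan).** Let $u_0\in L^2(\mathbb R)$. Then $\Sigma(u_0)$ is compact, and (CM) has a unique maximal solution with datum $u_0$. Its lifespan is $(T_-,T_+)$, where
$$T_+=\inf\{t>0:N(M_tu_0)\ne0\},\qquad T_-=\sup\{t<0:N(M_tu_0)\neq0\}.$$
For $0<t<T_+$,
$$u(t)=\Phi_t(u_0):=\mathcal T_t\,\mathcal N(M_tu_0).\tag{1.2}$$
For $T<T_+$, the solution map is Lipschitz from an $L^2$ ball around $u_0$ into $C([0,T];L^2)$. If $u_0\in H^\sigma$ with $0<\sigma\le1$ or $\sigma\in\mathbb N$, then $u$ is bounded in $H^\sigma$ on $[0,T]$. If $\Sigma(u_0)\cap\{s\ge0\}=\emptyset$, both bounds hold uniformly on $[0,\infty)$.

**Theorem 2 (soliton resolution).** Let $u_0\in L^2(\mathbb R)$.

(a) Suppose $T=T_+<\infty$, and let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $L_{M_Tu_0}$. As $t\uparrow T$,
$$u(t)=\sum_{j=1}^N\mathcal R_{\gamma_j(t),\mu_j(t),y_j(t)}+\Phi_T(u_0)+o_{L^2}(1),\qquad \mu_j\to0,\quad y_j\to2T\lambda_j .$$

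(b) Suppose $T_+=\infty$, and let $\lambda_1<\dots<\lambda_N$ ($N\geq 0$) be the eigenvalues of $L_{u_0}$. Define $u_+$ by $\widehat{u_+}=\mathcal N(u_0)$. As $t\to\infty$,
$$u(t)=\sum_{j=1}^Ne^{i\lambda_jx}\mathcal R_{\gamma_j(t),\mu_j(t),y_j(t)}+e^{it\partial_x^2}u_++o_{L^2}(1),\qquad \frac{\mu_j}t\to0,\quad \frac{y_j}t\to2\lambda_j .$$

(c) In case (a), suppose $x^ku_0\in L^2$ for all $k$. Then the parameters can be chosen so that $y_j$ and $e^{i\gamma_j}\mu_j^{1/2}$ are $C^\infty$ up to $t=T$. Hence, for each $j$, either $\mu_j\sim\ell_j(T-t)^{2k_j}$ with $\ell_j>0$ and an integer $k_j\ge1$, or $\mu_j$ vanishes to infinite order.

In particular, each blow-up point carries exactly one bubble. Also, $T_+$ is the lifespan in each space $H^\sigma$ of Theorem 1.

**Corollary 3 (sharp threshold).** If $\|u_0\|^2\le2\pi$, the solution is global and scatters in both time directions, unless $u_0=e^{-isx^2/2+i\lambda x}\mathcal R_{\gamma,\mu,y}$ for some values of the parameters.

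**Theorem 4 (generic global regularity).**

(a) The data with $\Sigma(u_0)=\emptyset$ form an open dense subset of $L^2$, of each $H^k$ ($k\in\mathbb N$), and of $\mathcal S$. Their solutions are global and scatter in both directions. Every $H^k$ norm that is initially finite stays bounded.

(b) The data with global solutions form a dense $G_\delta$ subset of $L^2_+$, of each $H^k_+$, and of $\mathcal S_+$.

Define $\Phi_t$ by (1.2) for all $t>0$ and by symmetry for $t<0$, and let $\Phi_0$ be the identity. Call $t\neq0$ *singular* for $u_0$ if $N(M_tu_0)\ne0$.

**Theorem 5 (continuation past blow-up).** The map $\Phi$ is the unique extension of the flow that is continuous from $\mathbb R\times L^2$ into $L^2$ with the weak topology. For $t\ne0$,
$$\|\Phi_t(u_0)\|^2=\|u_0\|^2-2\pi N(M_tu_0).$$
If $t$ is not singular, then $\Phi_{t+\tau}(u_0)=\Phi_\tau(\Phi_t(u_0))$ for all $\tau$. If $e^{\varepsilon x^2}u_0\in L^2$ for some $\varepsilon>0$, there are only finitely many singular times.

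**Theorem 6 (multi-bubble blow-up).** Let $T,\varepsilon>0$ and let $x_1,\dots,x_N$ be distinct points. There is $u_0\in\mathcal S_+$ with $\|u_0\|^2<2\pi N+\varepsilon$ whose solution has lifespan $(-\infty,T)$ and blows up exactly at $x_1,\dots,x_N$.

We do not prescribe the rates in Theorem 6, and we do not decide whether infinite-order vanishing occurs in Theorem 2(c).

### Quoted results and sources of ideas

Besides standard operator theory [RS], we use three facts.

- **(F1)** For $u_0\in H^3$, a classical solution exists for a time depending only on $\|u_0\|_{H^3}$ ([MP]; [CFL, Theorem 1.1]).
- **(F2)** Classical solutions satisfy $\partial_tu=P_uu$ and $\partial_tL_u=[P_u,L_u]$, where $P_u=-iD^2+2iuD\Pi\bar u$ ([GL]; without chirality, [KKK, Appendix D]).
- **(F3)** The nonzero $H^1(\mathbb R)$ solutions of $Dw=w\Pi(|w|^2)$ are the elements of $\mathcal M$ [GL].

Explicit formulas based on a commutator with $x$ go back to Gérard [G], and the relation $[x,P_u]=2L_u$ is used on the Hardy space in [KLV]. On the full line, we replace the boundary functional in those formulas by a wave operator. The identity in Lemma 2.2 is due to [GL] for regular chiral potentials, following Wu [W]. A distorted Fourier transform for the chiral Lax operator was constructed in [FR]. Section 6 follows the principle that embedded eigenvalues are unstable [AHS].

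## 2. The Lax operator with an $L^2$ potential

For $\operatorname{Im}z\ge0$ and $v\in L^2$, let
$$R(z)f(x)=i\int_{-\infty}^xe^{iz(x-y)}f(y)\,dy,\qquad K_v(z)=\Pi\bar vR(z)v\Pi .$$
Then $(D-z)R(z)f=f$, and the kernel of $R(z)$ is bounded by $1$. So $K_v(z)$ is Hilbert–Schmidt, depends continuously on $(v,z)$, and satisfies
$$\|K_v(z)-K_w(z)\|\le(\|v\|+\|w\|)\|v-w\|.\tag{2.1}$$
Symmetrizing the kernel gives
$$\operatorname{Im}\langle K_v(\lambda)h,h\rangle=\tfrac12\Big|\int e^{-i\lambda x}v\,\Pi h\Big|^2\qquad(\lambda\in\mathbb R).\tag{2.2}$$
We will also use that the commutator $[a,\Pi]$ with a function $a$ has kernel $\frac{i}{2\pi}\frac{a(x)-a(y)}{x-y}$.

Let $C_0$ denote the continuous functions vanishing at infinity. Define $L_vf=Df-v\Pi(\bar vf)$ on the domain of all $f\in L^2\cap C_0$ for which this distribution lies in $L^2$. If $v$ is bounded, the domain is $H^1$.

**Lemma 2.1.** $L_v$ is self-adjoint. For $\operatorname{Im}z>0$,
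$$(L_v-z)^{-1}f=R(z)(f+vh_z),\qquad h_z=(1-K_v(z))^{-1}\Pi\bar vR(z)f,\tag{2.3}$$
and $h_z=\Pi\bar v(L_v-z)^{-1}f$. The resolvent is norm continuous in $v\in L^2$.

*Proof.* Elements of the domain have derivative in $L^1+L^2$, so integration by parts shows that $L_v$ is symmetric.

Suppose $K_v(z)h=h$. Then $\varphi=R(z)vh\in L^2\cap C_0$ satisfies $h=\Pi\bar v\varphi$ and $L_v\varphi=z\varphi$. Symmetry forces $\varphi=0$, hence $h=0$. By the Fredholm alternative $1-K_v(z)$ is invertible, and (2.3) follows by substitution.

The conjugation $Jf(x)=\bar f(-x)$ satisfies $JL_vJ=L_{Jv}$, so $L_v-\bar z$ is onto as well. This proves self-adjointness. Continuity follows from (2.1) and (2.3). ∎

**Lemma 2.2.** Let $\lambda\in\mathbb R$, and let $\varphi\in C_0$ solve $(D-\lambda)\varphi=v\Pi(\bar v\varphi)$. Then
$$\varphi\in L^2\qquad\text{and}\qquad|\langle\varphi,v\rangle|^2=2\pi\|\varphi\|^2.$$
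Consequently the eigenvalues of $L_v$ are simple, and $N(v)\le\|v\|^2/2\pi$. Moreover, $h\mapsto R(\lambda)vh$ is a bijection from $\ker(1-K_v(\lambda))$ onto $\ker(L_v-\lambda)$, with inverse $\varphi\mapsto\Pi\bar v\varphi$.

*Proof.* Put $g=\bar v\varphi\in L^2$. Then $(|\varphi|^2)'=-2\operatorname{Im}(\bar g\,\Pi g)$. Let $I$ be an interval of length $\ell$, and let $a$ be real with $a'=\mathbf 1_I$. Integration by parts gives
$$\int_I|\varphi|^2=\frac1i\langle[a,\Pi]g,g\rangle=\frac1{2\pi}\iint\frac{a(x)-a(y)}{x-y}\,g(y)\bar g(x)\,dx\,dy.$$

Let $I_n=I+n\ell$. On $I_n\times I_m$ the difference quotient vanishes if $nm>0$. Otherwise it lies between $0$ and $3/(1+|n|+|m|)$. Put $S(\ell)=\sup_{|I|=\ell}\int_I|\varphi|^2$, which is finite. Hilbert's inequality and Cauchy–Schwarz give, for any $A>0$,
$$S(\ell)\le C\sup_{|I|=\ell}\sum_n\Big(\int_{I_n}|g|\Big)^2\le2C\Big(\int_{|x|<A}|g|\Big)^2+2C\|v\|^2_{L^2(|x|>A)}\,S(\ell).$$
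For large $A$ the last term can be absorbed. So $S(\ell)$ is bounded independently of $\ell$. Thus $\varphi\in L^2$ and $g\in L^1$. Letting $I\uparrow\mathbb R$ gives the stated identity.

By this identity, no eigenfunction is orthogonal to $v$, so eigenvalues are simple. Bessel's inequality bounds their number.

If $K_v(\lambda)h=h$, then $\int e^{-i\lambda x}vh=0$ by (2.2). Hence $R(\lambda)vh\in C_0$, and the first part shows that it lies in $\ker(L_v-\lambda)$. Conversely, an eigenfunction vanishes at $-\infty$, so it satisfies $\varphi=R(\lambda)v\Pi\bar v\varphi$. ∎

For $p=(s,\lambda)$ put $\theta_p(x)=sx^2/2-\lambda x$. Since $K_v(\lambda)=K_{e^{-i\lambda x}v}(0)$, we have $p\in\Sigma(u)$ exactly when $1-K_{e^{i\theta_p}u}(0)$ is not invertible.

**Lemma 2.3.** For $u\in L^2$, the set $\Sigma(u)$ is compact. If $F\subset\mathbb R^2$ is closed and disjoint from $\Sigma(u)$, then $(1-K_{e^{i\theta_p}w}(0))^{-1}$ exists and is bounded uniformly for $p\in F$ and $w$ in an $L^2$ ball around $u$.

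*Proof.* Let $W=\bar uR(0)u$. The operator $K_{e^{i\theta_p}u}(0)$ is unitarily equivalent to $\Pi_pW\Pi_p$, where
$$\Pi_p=e^{i\theta_p}\Pi e^{-i\theta_p}=\mathbf 1_{(0,\infty)}(D+\lambda-sx).$$

Suppose $|p_n|\to\infty$ and $p_n/|p_n|\to(\beta,\alpha)$. The operators $|p_n|^{-1}(D+\lambda_n-s_nx)$ converge to $\alpha-\beta x$ on the common core $\mathcal S$, hence in the strong resolvent sense. Zero is not an eigenvalue of the limit. So $\Pi_{p_n}\to\mathbf 1_E$ strongly, where $E=\{\alpha-\beta x>0\}$ [RS, Theorems VIII.24–25].

Since $W$ is compact, $\Pi_{p_n}W\Pi_{p_n}\to\mathbf 1_EW\mathbf 1_E$ in norm. The limit is a Hilbert–Schmidt Volterra operator, so its spectrum is $\{0\}$. Therefore the inverse exists and is uniformly bounded for large $|p|$. Continuity in $p$ and (2.1) finish the proof. ∎

For $f\in L^1\cap L^2$, put $\Gamma_vf(\lambda)=\Pi\bar vR(\lambda)f$. Plancherel's theorem in $\lambda$, at fixed $x$, gives $\int|R(\lambda)f(x)|^2d\lambda\le2\pi\|f\|^2$. Hence $\Gamma_v$ extends to a map $L^2\to L^2(\mathbb R_\lambda;L^2_x)$ of norm at most $\sqrt{2\pi}\|v\|$. For almost every $\lambda$ define
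$$\mathcal F_vf(\lambda)=\hat f(\lambda)+\frac1{\sqrt{2\pi}}\int e^{-i\lambda x}\,v\,\big[(1-K_v(\lambda))^{-1}\Gamma_vf(\lambda)\big]\,dx,\qquad\mathcal N(v)=\mathcal F_vv.\tag{2.4}$$
Throughout, derivatives with respect to $v$ are real Fréchet derivatives.

**Proposition 2.4.**

(i) If a Borel set $B$ contains no eigenvalue of $L_v$, then $\int_B|\mathcal F_vf|^2=\|\mathbf 1_B(L_v)f\|^2$. In particular (1.1) holds.

(ii) If a closed set $F\subset\mathbb R$ contains no eigenvalue of $L_v$, then $w\mapsto\mathbf 1_F\mathcal F_w$ is $C^\infty$ near $v$ in operator norm. Each derivative is bounded in terms of $\|w\|$ and $\sup_{\lambda\in F}\|(1-K_w(\lambda))^{-1}\|$.

(iii) If $v_n\to v$ and $f_n\to f$ in $L^2$, then $\mathcal F_{v_n}f_n\rightharpoonup\mathcal F_vf$.

*Proof.* The supremum in (ii) is locally bounded by Lemma 2.3. Formula (2.4) is built from bounded real-multilinear maps and inversion in $C_b(F;\mathcal B(L^2))$. This proves (ii).

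For (i), let $f\in L^1\cap L^2$ and $F_z=f+vh_z$. Away from the eigenvalues, $z\mapsto F_z\in L^1$ is continuous up to the real axis. For $z=\lambda+i\varepsilon$, (2.3) gives
$$\frac\varepsilon\pi\|(L_v-z)^{-1}f\|^2=\int\frac{\varepsilon/\pi}{(\xi-\lambda)^2+\varepsilon^2}|\widehat{F_z}(\xi)|^2d\xi\ \longrightarrow\ |\widehat{F_\lambda}(\lambda)|^2=|\mathcal F_vf(\lambda)|^2,$$
locally uniformly off the eigenvalues. Stone's formula gives (i) for such $f$. It extends to all $f$ by (ii) and density. By Lemma 2.2, each eigenspace carries mass exactly $2\pi$ of $v$, which gives (1.1).

For (iii), the sequence is bounded by (i). By (ii), it converges in $L^2$ outside every neighbourhood of a finite set. ∎

## 3. The solution formula

Let $u$ be a classical solution on $[0,T]$. The operators $iP_{u(t)}$ are self-adjoint on $H^2$ and are $C^1$ in $t$ as maps $H^2\to L^2$. By Kato's theorem, the equation $\partial_tf=P_uf$ has a unitary propagator $U(t)$, and $U(\cdot)f\in C_tH^2\cap C^1_tL^2$ for $f\in H^2$. By (F2),
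$$u(t)=U(t)u_0,\qquad L_{u(t)}=U(t)L_{u_0}U(t)^*.\tag{3.1}$$

**Proposition 3.1.** For $0<t\le T$, we have $U(t)=\mathcal T_t\mathcal F_{M_tu_0}M_t$. In particular $u(t)=\Phi_t(u_0)$.

*Proof.* Fix $t$. Write $U=U(t)$, $U_0=e^{it\partial_x^2}$ and $v=M_tu_0$.

*Step 1: conjugating the position operator.* Let $x_\varepsilon=(e^{i\varepsilon x}-1)/i\varepsilon$. For any multiplier $m$,
$$[x_\varepsilon,m(D)]=e^{i\varepsilon x}\,\frac{m(D)-m(D+\varepsilon)}{i\varepsilon}.$$
Apply this with $m(\xi)=\xi^2$ and $m(\xi)=\max(\xi,0)$. It shows that $[x_\varepsilon,P_u]:H^1\to L^2$ is uniformly bounded and converges strongly to $2L_u$. For $f\in\mathcal S$, (3.1) then gives
$$U^*x_\varepsilon Uf-x_\varepsilon f=\int_0^tU(\tau)^*[x_\varepsilon,P_{u(\tau)}]U(\tau)f\,d\tau\ \longrightarrow\ 2tL_{u_0}f.$$
Hence $xUf\in L^2$, and
$$U^*xUf=(x+2tL_{u_0})f=2tM_t^{-1}L_vM_tf.$$
Since $L_v$ is a bounded perturbation of $D$, the space $\mathcal S$ is a core. So, as self-adjoint operators,
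$$U^*xU=2tM_t^{-1}L_vM_t,\qquad U_0^*xU_0=2tM_t^{-1}DM_t.\tag{3.2}$$

*Step 2: very negative frequencies evolve freely.* Let $\hat f\in C_c^\infty$ and $g=e^{-i\sigma x}f$, with $\sigma$ large and positive. Duhamel's formula gives
$$\|(U^*-U_0^*)g\|\le2\int_0^t\|u(\tau)\|_\infty\,\big\|D\Pi\big(\bar u(\tau)\,e^{i(\tau-t)\partial_x^2}g\big)\big\|\,d\tau.$$
An output frequency $\xi>0$ requires a frequency $\eta\ge\xi+\sigma/2$ from $\bar u$, and then $\xi\le2\eta^2/\sigma$. So the last norm is at most $C\sigma^{-1}\|u(\tau)\|_{H^2}\|\hat f\|_1$. Therefore $e^{i\sigma x}U_0U^*e^{-i\sigma x}\to1$ strongly as $\sigma\to+\infty$. By (3.2), this says that
$$\Omega:=\operatorname*{s-lim}_{\sigma\to+\infty}e^{i\sigma D}e^{-i\sigma L_v}=M_tU_0^*UM_t^{-1}.$$

*Step 3: computing the limit.* Let $f\in L^1\cap L^2$. The Abel means
$$\varepsilon\int_0^\infty e^{-\varepsilon\sigma}e^{i\sigma D}e^{-i\sigma L_v}f\,d\sigma=f+i\int_0^\infty e^{-\varepsilon\sigma}e^{i\sigma D}v\Pi\bar v\,e^{-i\sigma L_v}f\,d\sigma$$
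converge in $L^2$ to $\Omega f$. The integral on the right converges in $L^1$. By Lemma 2.1, the Fourier transform of the right side at $\lambda$ is $\hat f(\lambda)+\widehat{vh_{\lambda+i\varepsilon}}(\lambda)$. Off a finite set, this tends to $\mathcal F_vf(\lambda)$. Thus $\widehat{\Omega f}=\mathcal F_vf$, and
$$U=U_0M_t^{-1}\Omega M_t=\mathcal T_t\mathcal F_vM_t.\qquad∎$$

**Proof of Theorem 1.** Lemma 2.3 shows that $\Sigma(u_0)$ is compact, so $T_+>0$. Fix $T<T_+$ and apply that lemma with $F=\{s\ge1/2T\}$. By Proposition 2.4(ii), there is an open ball $B$ around $u_0$ on which $\Phi_t$ is $C^\infty$, with each derivative bounded uniformly in $0\le t\le T$. If $\Sigma(u_0)\cap\{s\ge0\}=\emptyset$, take $F=\{s\geq 0\}$; the bounds are then uniform in $t\ge0$.

Let $w_0\in B\cap H^3$, and let $w$ be a maximal classical solution with this datum. Proposition 3.1 applies to the translates of $w$. So, as long as $w$ exists,
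$$w(t,\cdot+a)=\Phi_t\big(w_0(\cdot+a)\big).\tag{3.3}$$
Differentiating three times at $a=0$ bounds $\|w(t)\|_{H^3}$ uniformly for $t\le T$. By (F1), $w$ exists on $[0,T]$.

The uniform Lipschitz bound and the density of $H^3$ now show that, for every $w_0\in B$, the function $\Phi_t(w_0)$ is a solution on $[0,T]$ and is the only one. The identities (3.1) and (3.3) pass to the limit, with $U(t):=\mathcal T_t\mathcal F_{M_tu_0}M_t$ unitary.

The $H^k$ bounds follow by differentiating (3.3). For $0<\sigma<1$, use (3.3), the Lipschitz bound, and the description of $H^\sigma$ by the integral $\int_{|a|<a_0}\|f(\cdot+a)-f\|^2|a|^{-1-2\sigma}da$.

Finally suppose $T_+<\infty$. Then $N(M_{T_+}u_0)\ge1$, because $\Sigma(u_0)$ is closed. By Proposition 2.4(iii), $u(t)\rightharpoonup\Phi_{T_+}(u_0)$ as $t\uparrow T_+$. By (1.1) this limit has smaller mass than $u(t)$. So $u$ has no $L^2$-continuous extension to $T_+$. ∎

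## 4. Soliton resolution

**Lemma 4.1.** Let $w_n$ be bounded in $L^2$, and let $\chi_n\in\operatorname{Dom}L_{w_n}$ satisfy $\|\chi_n\|\to1$. Suppose there are $a\in\mathbb R$, $\delta>0$, $q\in L^2$ and $\rho_n\to0$ such that:

1. $\|\chi_n\|_{L^2(|x-a|>\rho_n)}\to0$;
2. $\rho_n\|L_{w_n}\chi_n\|\to0$;
3. $|w_n-\sqrt{2\pi}\chi_n|\le q+o_{L^2}(1)$ on $\{|x-a|<\delta\}$.

Then $\operatorname{dist}_{L^2}(\sqrt{2\pi}\chi_n,\mathcal M)\to0$.

*Proof.* Let $\eta$ be a smooth cutoff that equals $1$ near $a$ and is supported in $\{|x-a|<\delta/2\}$. Then
$$L_w(\eta\chi)=\eta L_w\chi+(D\eta)\chi+w[\eta,\Pi](\bar w\chi),$$
and $[\eta,\Pi]$ is bounded from $L^1$ to $L^\infty$. Thus $\eta\chi_n$ satisfies the same hypotheses, and $\eta\chi_n-\chi_n\to0$ in $L^2$. We replace $\chi_n$ by $\eta\chi_n$.

Let $|\chi_n|$ attain its maximum at $y_n$, and put $\mu_n=\|\chi_n\|_\infty^{-2}$. Hypothesis 1 gives $\mu_n=O(\rho_n)$. Apply the unitary map $f\mapsto\mu_n^{1/2}f(y_n+\mu_n\cdot)$ to $\chi_n$ and $w_n$, and keep their names. Now
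$$\|\chi_n\|_\infty=|\chi_n(0)|=1,\qquad D\chi_n=w_n\Pi(\bar w_n\chi_n)+o_{L^2}(1),$$
and $w_n-\sqrt{2\pi}\chi_n\to0$ in $L^2_{\rm loc}$.

Uniformly over subintervals $I$ of a fixed bounded interval,
$$\int_I|\chi_n'|\le\|w_n\|_{L^2(I)}\|w_n\|+o(1)\le C|I|^{1/2}+o(1).$$
By Arzelà–Ascoli, a subsequence of $\chi_n$ converges locally uniformly to some $\chi\in L^2\cap L^\infty$ with $|\chi(0)|=1$. Then $w_n\to w:=\sqrt{2\pi}\chi$ in $L^2_{\rm loc}$, and $\bar w_n\chi_n\rightharpoonup\bar w\chi$ in $L^2$.

Passing to the limit gives $Dw=w\Pi(|w|^2)$. Hence $w\in H^1$, and $w\in\mathcal M$ by (F3). In particular $\|\chi\|=1$, so $\chi_n\to\chi$ strongly. This argument applies to every subsequence, which proves the lemma. ∎

**Proof of Theorem 2(a),(b).** Let $T=T_+\le\infty$ and set $M_\infty=1$. Then $v_t:=M_tu_0\to v:=M_Tu_0$ in $L^2$ as $t\uparrow T$. By Lemma 2.2,
$$v=v_c+\sqrt{2\pi}\sum_j\varphi_j,$$
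where the $\varphi_j$ are orthonormal eigenfunctions of $L_v$ and $v_c$ is orthogonal to all of them.

By Proposition 2.4, $\mathcal F_{v_t}v_c\rightharpoonup\mathcal F_vv_c=\mathcal N(v)$. All these vectors have norm $\|v_c\|$, so the convergence is strong. Put
$$\psi_j(t)=U(t)M_T^{-1}\varphi_j=\mathcal T_t\mathcal F_{v_t}\varphi_j+o_{L^2}(1).$$
Then
$$u(t)=\mathcal T_t\mathcal N(v)+\sqrt{2\pi}\sum_j\psi_j(t)+o_{L^2}(1).\tag{4.1}$$
Up to $o_{L^2}(1)$, the first term equals $\Phi_T(u_0)$ in case (a) and $e^{it\partial_x^2}u_+$ in case (b).

The measure $|\mathcal F_{v_t}\varphi_j|^2d\lambda$ is the spectral measure of $\varphi_j$ for $L_{v_t}$. By resolvent continuity,
$$|\mathcal F_{v_t}\varphi_j|^2\,d\lambda\rightharpoonup\delta_{\lambda_j}.\tag{4.2}$$

Fix $j$ and a sequence $t_n\uparrow T$. Let $\xi=0$ in case (a) and $\xi=\lambda_j$ in case (b). Define
$$W_nf=(2t_n)^{1/2}(e^{-i\xi x}f)(2t_n\,\cdot),\qquad w_n=W_nu(t_n).$$
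By (4.2), there are $\rho_n\to0$ such that $\|W_n\psi_j(t_n)\|_{L^2(|x-\lambda_j|>\rho_n)}\to0$. Choose $f_n\in\operatorname{Dom}L_{u_0}$ with
$$f_n\to M_T^{-1}\varphi_j\ \text{ in }L^2,\qquad\rho_nt_n\|(L_{u_0}-\xi)f_n\|\to0.$$
In case (a), any sufficiently slow approximation works. In case (b), take $f_n=\varphi_j$.

Put $\chi_n=W_nU(t_n)f_n$. By (3.1) and scaling, $\|L_{w_n}\chi_n\|=2t_n\|(L_{u_0}-\xi)f_n\|$. So hypotheses 1 and 2 of Lemma 4.1 hold with $a=\lambda_j$. Hypothesis 3 holds with $q=|\mathcal N(v)|$, by (4.1), (4.2) and the fact that the eigenvalues are distinct. Therefore
$$\operatorname{dist}\big(\sqrt{2\pi}\,e^{-i\xi x}\psi_j(t),\mathcal M\big)\to0\qquad(t\uparrow T).$$
Choose solitons that nearly attain this distance. Then (4.2) forces $\mu_j/t\to0$ and $y_j/2t\to\lambda_j$. ∎

**Proof of Corollary 3.** If $\Sigma(u_0)=\emptyset$, apply Theorems 1 and 2(b). Otherwise take $p\in\Sigma(u_0)$ and put $v=e^{i\theta_p}u_0$. A unit vector $\varphi\in\ker L_v$ satisfies $|\langle\varphi,v\rangle|^2=2\pi\ge\|v\|^2$. So $v$ is a multiple of $\varphi$. Thus $v$ is bounded and $L_vv=0$, and (F3) gives $v\in\mathcal M$. ∎

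*Remark.* For the defocusing equation, $K_v$ is replaced by $-K_v$, and the identity of Lemma 2.2 becomes $|\langle\varphi,v\rangle|^2=-2\pi\|\varphi\|^2$. There are then no eigenvalues. The same proofs give global well-posedness and scattering on all of $L^2(\mathbb R)$.

## 5. Potentials with an eigenvalue

Suppose $0$ is an eigenvalue of $L_{v_0}$. Let $h_0$ be a unit vector spanning $\ker(1-K_{v_0}(0))$. By (2.2), the imaginary part of $K_{v_0}(0)$ annihilates $h_0$, so $K_{v_0}(0)^*h_0=h_0$. Hence the eigenvalue $1$ is algebraically simple.

For $v$ near $v_0$, the operator $K_v(0)$ therefore has exactly one eigenvalue $\kappa(v)$ near $1$. Let $h(v)\in L^2_+$ be its eigenvector, normalized by $\langle h(v),h_0\rangle=1$. Both are real-analytic in $v$. Put $c(v)=\int v\,h(v)$. By (2.2),
$$\operatorname{Im}\kappa=\frac{|c|^2}{2\|h\|^2},\qquad\text{so}\qquad\ker L_v\neq\{0\}\iff\operatorname{Re}\kappa(v)=1\ \text{ and }\ c(v)=0.\tag{5.1}$$

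**Lemma 5.1.** At $v=v_0$, write $h=h_0$ and $\varphi=R(0)vh$. Then
$$d\kappa(w)=2\operatorname{Re}\int wh\bar\varphi,\qquad dc(w)=\int wh\bar m+\int\bar w\varphi\bar k,$$
where $k\in L^2$ and $m(x)=1-i\int_x^\infty vk$. Moreover $|m(\pm\infty)|=1$. If $xv\in L^2$, then
$$d\kappa(-ixv)=\|\varphi\|^2>0.\tag{5.2}$$

*Proof.* Write $K=K_v(0)$. For $f\in L^2_+$, Fubini's theorem gives
$$\langle dK(w)h,f\rangle=\int\bar w\varphi\bar f+\int wh\ \overline{\Big(-i\int_x^\infty vf\Big)}\,dx.\tag{5.3}$$
We have $d\kappa=\langle dK\,h,h\rangle$. Also $-i\int_x^\infty vh=\varphi$, because $\int vh=0$. This gives the formula for $d\kappa$.

The vector $\Pi\bar v$ is orthogonal to $h$. So there is $k\in L^2_+$ with $k\perp h$ and $(1-K^*)k=\Pi\bar v$. Differentiating the eigenvalue equation gives $(1-K)\,dh=dK\,h-d\kappa\,h$. Therefore
$$\int v\,dh=\langle dh,(1-K^*)k\rangle=\langle dK\,h,k\rangle,$$
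and (5.3) gives the formula for $dc$.

Put $\beta=\int vk$. Taking imaginary parts in $\langle(1-K^*)k,k\rangle=\bar\beta$ gives $|\beta|^2/2=-\operatorname{Im}\beta$. Thus $|m(-\infty)|=|1-i\beta|=1$.

Finally, $vh=D\varphi$ gives $d\kappa(-ixv)=-\int x(|\varphi|^2)'=\|\varphi\|^2$. ∎

Now let $u_0\in\langle x\rangle^{-2}L^2$ and $(s_0,\lambda_0)\in\Sigma(u_0)$. Evaluating $\kappa$ and $c$ at $e^{i\theta_{(s,\lambda)}}u$ gives $C^1$ functions of $(u,s,\lambda)\in\langle x\rangle^{-2}L^2\times\mathbb R^2$ near $(u_0,s_0,\lambda_0)$. By (5.2), the equation $\operatorname{Re}\kappa=1$ can be solved as $\lambda=\Lambda(u,s)$. Let $C(u,s)$ be the value of $c$ at that point. Locally,
$$(s,\lambda)\in\Sigma(u)\iff\lambda=\Lambda(u,s)\ \text{ and }\ C(u,s)=0.\tag{5.4}$$

**Proof of Theorem 2(c).** Apply this construction at $(1/2T,\lambda_j)$ with $u=u_0$ fixed, and use $t=1/2s$ as the variable. Since $u_0$ decays rapidly, $\kappa$, $c$, $\Lambda$ and $C$ are smooth. Also $C(T)=0$, and $C(t)\ne0$ for $t<T$.

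Let $\alpha=\partial_\lambda\operatorname{Re}\kappa(T,\lambda_j)>0$ and $\varepsilon(t)=|C(t)|^2/2\alpha$. We have $c=C(t)+O(|\lambda-\Lambda(t)|)$. With (5.1), this gives
$$1-\kappa=-(\alpha+o(1))\big(\lambda-\Lambda(t)+i\varepsilon(t)\big)\qquad\text{as }(t,\lambda)\to(T,\lambda_j).$$

Since $u_0\in L^1$, the vector $\Gamma_{v_t}v_t(\lambda)$ is continuous in $(t,\lambda)$. In (2.4), split $(1-K)^{-1}$ using the Riesz projection onto $h$. The complementary part is bounded. So, for a continuous function $b$ and a constant $b_0$,
$$\mathcal N(v_t)(\lambda)=\frac{b\,c}{1-\kappa}+O(1)=(b_0+o(1))\,\mathcal R_{\arg C(t),\varepsilon(t),\Lambda(t)}(\lambda)+O(1).$$

Compare this with (4.1) and (4.2) on a neighbourhood of $\lambda_j$ that shrinks sufficiently slowly. We obtain
$$\sqrt{2\pi}\,\mathcal F_{v_t}\varphi_j=b_0\mathcal R_{\arg C,\varepsilon,\Lambda}+o_{L^2}(1),$$
and hence $|b_0|=1$. Now apply $\mathcal T_t$. The factor $e^{ix^2/4t}$ is asymptotically constant on the bubble. So we may take $y_j=2t\Lambda(t)$, and take $e^{i\gamma_j}\mu_j^{1/2}$ to be a constant multiple of $\sqrt t\,C(t)$. ∎

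## 6. Generic global regularity and continuation

Throughout this section, $(\mathcal X,\mathcal P)$ is either $(\mathcal S,\mathbb R^2)$ or $(\mathcal S_+,\{s\ne0\})$. For $p_j=(s_j,\lambda_j)\in\Sigma(u)$, let $\kappa_j$ and $c_j$ denote the functions $w\mapsto\kappa(e^{i\theta_{p_j}}w)$ and $w\mapsto c(e^{i\theta_{p_j}}w)$, defined near $u$.

**Lemma 6.1.** Let $u\in L^2$ with $xu\in L^\infty$. Let $p_j$ be finitely many distinct points of $\Sigma(u)\cap\mathcal P$. Suppose that $\alpha_j\in\mathbb C$ and $\beta_j\in\mathbb R$ satisfy
$$\sum_j\big(\operatorname{Re}(\alpha_j\,dc_j)+\beta_j\,d\kappa_j\big)=0\quad\text{on }\mathcal X,$$
with differentials taken at $u$. Then every $\alpha_j$ is zero.

*Proof.* Use the notation of Lemma 5.1 with $v=e^{i\theta_{p_j}}u$. The function $g=\bar v\varphi$ satisfies $xg\in L^2$, and $\int g\ne0$ by Lemma 2.2. The commutator formula gives
$$xh=\Pi(xg)+\frac i{2\pi}\int g.$$
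Also $m(x)=m(\pm\infty)+O(|x|^{-1/2})$ as $x\to\pm\infty$. The products $h\bar\varphi$ and $\varphi\bar k$ lie in $L^1\cap L^2$. So the given functional is $w\mapsto\operatorname{Re}\int w\Psi$, where $\Psi\in L^2$ and
$$\Psi-\sum_l\alpha_lb_l^\pm\frac{e^{i\theta_{p_l}}}x\in L^1(\pm x>1),\qquad\text{with constants }b_l^\pm\ne0.$$
Since $\mathcal X$ is a complex vector space, $\int w\Psi=0$ for all $w$ in its $L^2$ closure.

Fix $j$. Take a nonzero function $0\le\chi\in C_c^\infty$ supported in one open half-line. If $s_j\ne0$, choose the half-line $\{s_jx<0\}$. Put $w_r=e^{-i\theta_{p_j}}\chi(x/r)$. As $r\to\infty$,
$$\int w_r\Psi\longrightarrow\alpha_jb_j^\pm\int\frac{\chi(x)}x\,dx.$$
Here the terms with $l\ne j$ tend to zero after one integration by parts.

If $\mathcal X=\mathcal S$, the left side is zero, so $\alpha_j=0$. If $\mathcal X=\mathcal S_+$, then $-\theta_{p_j}'\gtrsim r$ on the support of $w_r$. Two integrations by parts give $|\widehat{w_r}(\xi)|\lesssim(r+|\xi|)^{-1}$ for $\xi<0$. Hence $\|(1-\Pi)w_r\|\to0$, so the left side tends to zero. Again $\alpha_j=0$. ∎

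**Proposition 6.2.** Let $p_1,\dots,p_N\in\mathcal P$ be distinct, with $N\ge0$. Let $Z$ be the set of $u\in\mathcal X$ such that every $p_j$ lies in $\Sigma(u)$ and $d\kappa_1,\dots,d\kappa_N$ are linearly independent on $\mathcal X$. Then
$$\Sigma(u)\cap\mathcal P=\{p_1,\dots,p_N\}$$
for a dense set of $u\in Z$.

*Proof.* The set $Z$ is open in a closed subset of a separable Fréchet space. So it is a Baire space with a countable base. It therefore suffices to prove the following local statement. If $u_0\in Z$ and $p_0\in\Sigma(u_0)\cap\mathcal P$ differs from $p_1,\dots,p_N$, then the pairs $(u,p)$ near $(u_0,p_0)$ with $p\in\Sigma(u)$ project to a nowhere dense subset of $Z$.

Let $\mathbf F=(\operatorname{Re}\kappa_j-1,\,c_j)_{1\le j\le N}$, so that $Z=\{\mathbf F=0\}$ near $u_0$. Let $C(u,s)$ be the function of (5.4) at $p_0$. At the base point, $d_uC=dc_0+\zeta\,d\kappa_0$ for some $\zeta\in\mathbb C$. By Lemma 6.1 and the definition of $Z$, the map
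$$(d\mathbf F,d_uC):\mathcal X\to(\mathbb R\times\mathbb C)^N\times\mathbb C$$
is onto. Choose a real subspace $E\subset\mathcal X$ of dimension $3N+2$ on which it is bijective. It remains bijective on $E$ for $u$ in an open neighbourhood $O$ of $u_0$ and $s$ in a compact interval $I$ around $s_0$.

Let
$$B=\{u\in Z\cap O:\ C(u,s)=0\text{ for some }s\in I\}.$$
This set is closed in $Z\cap O$. For $u\in B$, the set $Y=(u+E)\cap Z\cap O$ is a two-dimensional $C^1$ manifold. By the implicit function theorem, $\{(y,s)\in Y\times I:C(y,s)=0\}$ lies in a one-dimensional $C^1$ manifold. Its projection $B\cap Y$ therefore has measure zero in $Y$. So $u$ is not an interior point of $B$, and $B$ is nowhere dense. By (5.4), this proves the local statement. ∎

**Proof of Theorem 4.** Take $N=0$ in Proposition 6.2, so that $Z=\mathcal X$. This gives density in $\mathcal S$ and in $\mathcal S_+$, and hence in the larger spaces. The condition $\Sigma=\emptyset$ is open by Lemma 2.3. By the same lemma, the condition $\Sigma\cap\{|s|\ge1/n\}=\emptyset$ is open for each $n$. So the global data form a $G_\delta$ set. The remaining assertions follow from Theorems 1 and 2(b). ∎

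**Proof of Theorem 5.** Weak continuity follows from Proposition 2.4(iii) for $t\ne0$, and from Theorem 1 at $t=0$. Uniqueness follows because global data are dense. The mass identity is (1.1).

Choose global classical solutions $u_n$ with $u_n(0)\to u_0$ in $L^2$. If $t$ is not singular, then $u_n(t)\to\Phi_t(u_0)$ strongly, because the norms converge. Passing to the weak limit in $u_n(t+\tau)=\Phi_\tau(u_n(t))$ gives the group law.

If $e^{\varepsilon x^2}u_0\in L^2$, then $\Lambda$ and $C$ in (5.4) are real-analytic in $s$. So near each of its non-isolated points, $\Sigma(u_0)$ is a graph over an open interval of $s$. The non-isolated points thus form a compact set with no point of maximal $s$. This set must be empty, and so $\Sigma(u_0)$ is finite. ∎

## 7. Multi-bubble blow-up

The potentials in the next lemma are multisolitons in the sense of [GL].

**Lemma 7.1.** Let $\lambda_1,\dots,\lambda_N$ be distinct real numbers. There is $v$ with $xv\in L^\infty$ and $\|v\|^2=2\pi N$ such that $L_v$ has eigenfunctions $\varphi_j$ with eigenvalues $\lambda_j$. Moreover, the functions $\bar\varphi_j\Pi(\bar v\varphi_j)$ are linearly independent over $\mathbb R$.

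*Proof.* Multiplication of $v$ by $e^{i\xi x}$ shifts all eigenvalues by $\xi$, so we may assume $\lambda_1=0$. In $\mathbb C^N$, let $e=e_1$ and $\mathbf 1=(1,\dots,1)^T$. Define
$$\Delta=\operatorname{diag}(\lambda_j),\qquad Y_{jk}=\frac i{\lambda_j-\lambda_k}\ \ (j\ne k),\qquad Y_{jj}=0,\qquad X=Y-iee^*.$$
Then $Y$ is Hermitian, and
$$[\Delta,X]=[\Delta,X^*]=[\Delta,Y]=-i(I-\mathbf 1\mathbf 1^*).\tag{7.1}$$

*The spectrum of $X$ lies in the open lower half-plane.* It lies in the closed lower half-plane because $Y$ is Hermitian. Suppose $Xf=yf$ with $y$ real. Then $e^*f=0$ and $Yf=yf$. Write $f=\Delta f'$ with $e^*f'=0$. We have $e^*[\Delta,Y]f'=0$, so (7.1) gives $\mathbf 1^*f'=0$. We also have $f'^*[\Delta,Y]f'=0$, so (7.1) gives $f'=0$.

*The eigenfunctions.* Put $G(x)=(x-X)^{-1}$ and $\mathcal Ef=e^*Gf\in L^2_+$. The resolvent identity gives $2iG^*ee^*G=G^*-G$. Hence
$$\|\mathcal Ef\|^2=\pi|f|^2,\qquad\Pi\big(\overline{\mathcal Eg}\,\mathcal Ef\big)=\tfrac i2\,g^*Gf.$$
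Let $v=\sqrt2\,\mathcal E\mathbf 1$, so that $\|v\|^2=2\pi N$. By (7.1) and $e^*\Delta=0$,
$$L_v\mathcal Ef=ie^*G(I-\mathbf 1\mathbf 1^*)Gf=-e^*[\Delta,G]f=\mathcal E\Delta f.$$
So we can take $\varphi_j=\mathcal Ee_j$.

*Independence.* A real linear relation among the functions $\bar\varphi_j\Pi(\bar v\varphi_j)$ reads $\mathbf 1^*GBG^*e=0$, with $B$ real and diagonal. The matrices $X$ and $X^*$ have disjoint spectra. So $XS-SX^*=B$ has a unique solution $S$, and $S^*=-S$ by uniqueness.

We have $GBG^*=GS-SG^*$. Separating the poles in the two half-planes gives $\mathbf 1^*SG^*e=0$. This says $\mathcal E(S\mathbf 1)=0$, so $S\mathbf 1=0$ and $\mathbf 1^*S=0$. Thus $S$ commutes with the matrix in (7.1).

Commuting $XS-SX^*=B$ with $\Delta$ now gives $X[\Delta,S]-[\Delta,S]X^*=0$. Hence $[\Delta,S]=0$, and $S$ is diagonal. Since $S\mathbf 1=0$, we conclude that $S=0$ and $B=0$. ∎

**Proof of Theorem 6.** Put $\lambda_j=x_j/2T$ and $p_j=(1/2T,\lambda_j)$. Let $u_*=M_T^{-1}v$, with $v$ from Lemma 7.1. By Lemmas 5.1 and 7.1, the differentials $d\kappa_j$ are independent at $u_*$. By Lemma 6.1 with $\mathcal X=\mathcal S$, the map $\mathbf F=(\operatorname{Re}\kappa_j-1,c_j)_j$ is a submersion on $L^2$ at $u_*$.

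The space $\mathcal D=\{f:\hat f\in C_c^\infty\}$ is dense in $L^2$. So it contains a real subspace $E$ of dimension $3N$ on which $d\mathbf F(u_*)$ is bijective. Take $u'\in\mathcal D$ close to $u_*$. The implicit function theorem gives $u_1\in u'+E\subset\mathcal D$, close to $u_*$, with $\mathbf F(u_1)=0$. We may assume that $\|u_1\|^2<2\pi N+\varepsilon$ and that the $d\kappa_j(u_1)$ are independent on $E$.

Now apply the map $f\mapsto e^{i\xi x}f(x+2T\xi)$. It changes each $e^{i\theta_{p_j}}f$ only by a translation and a constant phase. It therefore preserves the conditions $p_j\in\Sigma$ and the functions $\kappa_j$. For large $\xi$, it maps $u_1$ and $E$ into $\mathcal S_+$.

Thus the set $Z$ of Proposition 6.2, with $\mathcal X=\mathcal S_+$, contains a point of mass less than $2\pi N+\varepsilon$. That proposition gives $u_0\in\mathcal S_+$ with the same mass bound and
$$\Sigma(u_0)\cap\{s\ne0\}=\{p_1,\dots,p_N\}.$$
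Theorems 1 and 2(a) finish the proof. ∎
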